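\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\zz}{\ensuremath{\mathbb{Z}}}
\newcommand{\tree}{\ensuremath{\mathcal{T}}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title{The Classification of Legendrian Two-Bridge Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A word on four strands is attached to each Legendrian two-bridge
  link in the standard contact $3$-sphere.  The class of this word
  under five local moves and two symmetries is a complete invariant of
  Legendrian isotopy.  The proof follows a convex bridge sphere across
  the link and records how bypasses permute four points on its
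  dividing curve.  As applications, every Legendrian two-bridge link
  is shown to destabilize to one of maximal Thurston-Bennequin number,
  the maximal representatives are listed in terms of a continued
  fraction, and all transverse two-bridge knots are classified.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Legendrian Knots}

A smooth knot type contains many Legendrian isotopy classes, and the
central task of Legendrian knot theory is to tell them apart and to
list them.  The Thurston-Bennequin number $tb$ and the rotation number
$r$ suffice for unknots \cite{ef} and for torus knots and the figure
eight knot \cite{eh}.  They do not suffice for Chekanov's $5_2$ knots
\cite{chv}, which are separated by a differential graded algebra read
from a diagram.  Sabloff \cite{sabloff} carried this combinatorial
approach from the standard $3$-space to contact circle bundles.
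Invariants of this kind can show that two knots differ, but they do
not show that a list of knots is complete.

Two-bridge knots are the natural place to ask for a complete answer.
Ng computed their maximal Thurston-Bennequin numbers \cite{ng}.
Ozsv\'ath and Stipsicz \cite{os} and F\"oldv\'ari \cite{foldvari}
found families with many representatives that share their classical
invariants.  Etnyre, Ng, and V\'ertesi classified Legendrian and
transverse twist knots \cite{env}, and F\"oldv\'ari and V\'ertesi
recently obtained bounds for double twist knots \cite{fv}.  The atlas
\cite{atlas} gives partly conjectural lists for small knots.  The
algorithm of Dynnikov and Prasolov \cite{dp} compares any two given
Legendrian knots, but does not describe an infinite family.  The goal
of this paper is a combinatorial invariant that is complete for all
two-bridge links, together with the classification that it yields.

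\subsection{Words from Bridge Spheres}

A convex sphere in the standard $S^3$ has a single dividing curve.  A
Legendrian link can be made to cross the sphere along that curve, so
the intersection points acquire a cyclic order.  When a bridge sphere
is swept from one pair of bridges to the other, the cyclic order
changes by transpositions of neighbors.  The list of these
transpositions is the word of the link.

\begin{thm} \label{thm:overall}
  Every Legendrian representative of a nontrivial two-bridge link is
  described by a word.  Two words describe Legendrian isotopic links
  if and only if they are related by five explicit local moves,
  relabeling of the strands, and reading backwards.
\end{thm}

Theorem~\ref{thm:invariance} makes this precise.  To state the
applications, write the fraction of a nontrivial two-bridge link as
\[
  [n_1,\dots,n_m] = n_1-\cfrac{1}{n_2-\cfrac{1}{\ddots-\cfrac{1}{n_m}}},
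  \qquad n_i\ge 2.
\]

\begin{thm} \label{thm:apps}
  Let $K$ be an oriented two-bridge link with fraction
  $[n_1,\dots,n_m]$.
  \begin{enumerate}
  \item Every Legendrian representative of $K$ is obtained by
    stabilizing one of maximal Thurston-Bennequin number
    $\overline{tb}$.
  \item If $m=1$, there is one representative with $tb=\overline{tb}$.
    If $m\ge2$, these representatives correspond to the elements of
    \[
      \{\pm\}\times\prod_{i=2}^{m-1}\{0,1,\dots,n_i\}
    \]
    modulo an explicit move for each inner entry $n_i=2$, and modulo a
    symmetry group of order $2$ or $4$.
  \item If $K$ is a knot, its transverse representatives of
    non-maximal self-linking number are determined by that number.
    Those of maximal self-linking number correspond to the elements of
    an explicit product $\prod_j\{0,\dots,\ell_j\}$ modulo the same
    group.
  \item If $K$ is a knot, a Legendrian representative with
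    $tb\le\overline{tb}-2$ is determined by $tb$, $r$, and its two
    transverse push-offs.
  \end{enumerate}
\end{thm}

For knots with $tb=\overline{tb}-1$, and for stabilized two-component
links, the classification is given by Theorem~\ref{thm:overall}; no
closed formula is claimed in those cases.

Several ingredients come from earlier work.  Decorated continued
fractions are modeled on the classification of tight lens spaces by
Giroux \cite{giroux} and Honda \cite{honda}.  The decomposition of
Legendrian braids into elementary pieces is due to Etnyre and
V\'ertesi \cite{ev}; the letters and trips below are the spherical
analogues of their generators $X$ and $S,Z$.  Completeness of the
moves rests on B.~Tian's theorem on relations among bypasses
\cite{tian}.

The rest of the paper has four sections.  Section~\ref{sec:geom}
collects the contact geometry and cuts a Legendrian two-bridge link
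into two caps and a layer.  Section~\ref{sec:defn} defines words and
moves, states Theorem~\ref{thm:invariance}, and works an example.
Section~\ref{sec:apps} deduces Theorem~\ref{thm:apps}.  The proof of
Theorem~\ref{thm:invariance} is postponed to
Section~\ref{sec:invariance}.

\section{Geometry of Legendrian Plats}
\label{sec:geom}

\subsection{Basic Notions of Contact Geometry}
\label{sec:basics}

Contact structures are co-oriented, and contactomorphisms preserve the
co-orientation.  The language of convex surfaces and bypasses is that
of \cite{honda}.  In particular, convex boundaries with the same
dividing set are identified by Giroux flexibility.  The following
results will be used.

\begin{enumerate}
\item[(Q1)] A convex sphere in a tight manifold has connected dividing
  set.  The tight contact structure on $S^3$, or on a ball with given
  convex boundary, is unique up to isotopy.  Every contactomorphism of
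  the standard $S^3$ is contact isotopic to the identity \cite{yasha}.
\item[(Q2)] Smoothly isotopic Legendrian links become Legendrian
  isotopic after each has been stabilized suitably \cite{ft, dg}.  The
  argument is local, and applies equally to systems of arcs that agree
  near their ends and are isotopic relative to them; see \cite{bi} for
  Legendrian graphs.
\item[(Q3)] The positive transverse push-off identifies Legendrian
  knots up to negative stabilization with transverse knots
  \cite{efm, eh}.
\item[(Q4)] Any two $2$-bridge spheres of a nontrivial two-bridge link
  are isotopic through bridge spheres \cite{schubert, otal, st}.
\end{enumerate}

The main input is a presentation of contact structures on a thickened
surface.  Its first half is due to Giroux and Honda
\cite{giroux, honda-gluing} and its second half to B.~Tian
\cite{tian}; see \cite[Section~2]{ht}, and also \cite{bhh}.

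\begin{thm} \label{thm:bypass}
  Let $P$ be a compact oriented surface.  Consider contact structures
  on $P\times[0,1]$ that are invariant in the $[0,1]$ direction near
  $\partial P\times[0,1]$, and for which $P\times\{0\}$ and
  $P\times\{1\}$ are convex with Legendrian boundary.  Each one is
  isotopic to a sequence of bypass attachments.  Two sequences give
  isotopic structures if and only if they are related by isotopy, by
  inserting or deleting trivial bypasses, and by exchanging
  consecutive bypasses whose attaching arcs are disjoint.
\end{thm}

\subsection{Levels, Layers, and Caps}
\label{sec:layers}

A \textbf{level} is a convex sphere whose dividing set $\Gamma$ is a
circle, together with four points on $\Gamma$ labeled $1,2,3,4$.  A
\textbf{layer} is a tight contact structure on $S^2\times[0,1]$ whose
two boundary spheres are levels with the same marked points, and which
is invariant in the $[0,1]$ direction near the four \textbf{strands}
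over those points.  The strands are Legendrian.  Layers are read from
left to right, and are taken up to contactomorphisms that preserve the
labeled strands and the two ends.  Deleting neighborhoods of the
strands leaves $P\times[0,1]$, where $P$ is a four-holed sphere, so
Theorem~\ref{thm:bypass} applies.

The attaching arc of a bypass on a level runs from a point
$A\in\Gamma$ through $R_+$ to a point $B\in\Gamma$, and then through
$R_-$ to a point $C\in\Gamma$.  Since $R_\pm$ are disks, the three
points determine the arc.  The bypass cuts $\Gamma$ at $A,B,C$ and
reconnects the ends by a cyclic permutation.  The result is connected
for exactly one of the two cyclic orders of $A,B,C$, and by (Q1) only
that order occurs in a layer.  Orient $\Gamma$ so that this order is
positive, and call the positive direction \textbf{up}.  This
orientation differs from that of $\partial R_+$ by a universal sign.

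Write $I=[A,B]$, $J=[B,C]$, and $L=[C,A]$.  The effect of the bypass
is to exchange the arcs $I$ and $J$.  It is determined by the marked
points in these arcs, and will be denoted by $\langle I,J\rangle$.  It
is trivial exactly when $I$ or $J$ has no marked point.

\begin{lem} \label{lem:elementary}
  \begin{enumerate}
  \item For adjacent points $p,q$, the bypass $\langle p,q\rangle$
    changes $\Gamma$ by a half twist about the arc from $p$ to $q$.
    The handedness is always the same.
  \item Let $Q$ consist of the three points other than $p$.  Each of
    $\langle p,Q\rangle$ and $\langle Q,p\rangle$ stabilizes the
    strand $p$ once, and the two stabilizations have opposite signs.
  \end{enumerate}
\end{lem}

\begin{proof}
  In each case the attaching arc lies in a disk $D$ that meets
  $\Gamma$ in one arc and contains only the points $p,q$, respectively
  $p$.  Performing the bypass in $D$ gives a half twist in the first
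  case and a Dehn twist about $p$ in the second.  In the second case,
  then, the strand is an unknotted arc in the tight ball
  $D\times[0,1]$ whose twisting differs by one from that of the
  straight arc.  By the classification of such arcs \cite{ef, ev}, it
  is a single stabilization.  The half turn about the strand reverses
  the co-orientation and exchanges the two bypasses, so their signs
  are opposite.
\end{proof}

For an oriented strand $p$, let $\eps(p)=\pm$ be the sign of the
stabilization $\langle p,Q\rangle$.  Two strands have the same sign
exactly when they run in the same direction.

A standard neighborhood of a Legendrian arc is a ball whose dividing
circle passes through the ends of the arc.  A \textbf{cap} consists of
two such balls joined by a contact $1$-handle.  Equivalently, it is a
standard neighborhood of two Legendrian arcs joined by a Legendrian
\textbf{tunnel}.  Its boundary is a level on which the two ends of
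each arc are adjacent.  The labeled cap is determined by the cyclic
order and by the pairs that are joined.

A \textbf{plat} is the union of a left cap, a layer, and a right cap.
When the strands are forgotten, every bypass in the layer is trivial.
A plat is therefore a Legendrian link in the standard $S^3$, and by
(Q1) it is well defined up to Legendrian isotopy.

\begin{prop} \label{prop:plat}
  Every Legendrian two-bridge link $\Lambda$ is a plat.
\end{prop}

\begin{proof}
  Each side of a bridge sphere is a regular neighborhood of two short
  arcs of $\Lambda$ joined by a tunnel.  The tunnel is dual to the
  disk that separates the two bridges, and is unique up to isotopy.
  Make both tunnels Legendrian and take standard neighborhoods.  The
  region between these caps is a smooth product containing four
  vertical strands, and the product structure can be chosen to extend
  the invariant structure on standard neighborhoods of the strands.
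\end{proof}

\section{A Combinatorial Definition of the Invariant}
\label{sec:defn}

\subsection{Words}
\label{sec:words}

A \textbf{pairing} is a partition of the four strands into two pairs;
there are three of them.  Write $\bar x$ for the complement of a pair
$x$.  In a cyclic order, the adjacent pairs make up two pairings.

\begin{defn}
  A \textbf{word} consists of an initial cyclic order, a sequence of
  \textbf{letters}, and left and right \textbf{caps}.  A letter is a
  pair $(pq)$ that is adjacent in the current cyclic order; the lower
  strand passes up across the other, producing the next order.  The
  caps are pairings by adjacent pairs in the first and last orders.
  An \textbf{orientation} gives each strand a sign $\eps$, with
  opposite signs on strands that are joined by a cap.
\end{defn}

A word describes a plat: the letter in which $p$ passes up across $q$
is the bypass $\langle p,q\rangle$.  Words with only a left cap, or
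with no caps, will also be used.

A \textbf{block} is a maximal string of letters with the same pairing.
Two consecutive letters with different pairings share a strand, which
passes two others in the same direction; they form a \textbf{trip}.
The \textbf{loop} $U(p)$ consists of three letters in which $p$ passes
up across all other strands, and the loop $D(p)$ is the same with $p$
passing down.  Loops restore the cyclic order.  They are the bypasses
of Lemma~\ref{lem:elementary}(2), as Section~\ref{sec:pf-layers}
shows, so $U(p)$ is a stabilization of sign $\eps(p)$ and $D(p)$ is
one of sign $-\eps(p)$.

In an oriented word, one pairing joins strands of equal sign.  Call it
\textbf{parallel}, and call its letters \textbf{neutral}.  Any other
letter is \textbf{positive} or \textbf{negative} according to the sign
of the strand that passes up.  A loop consists of one neutral letter
and two letters that have the sign of the loop.

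\subsection{The Moves}
\label{sec:moves}

The following moves, and their inverses, may be applied wherever they
make sense.
\begin{enumerate}
\item[(M1)] $x\bar x=\bar x x$.
\item[(M2)] $(pq)(pr)(qr)=(qr)(pr)(pq)$, for consecutive strands
  $p,q,r$.
\item[(M3)] $x\,y\,y\,\bar x=\bar x\,y\,y\,x$, when $x$ and $y$ have
  different pairings.
\item[(M4)] The loops $U(p)$ and $D(p)$ commute with every letter.
\item[(M5)] If the left cap and the first two letters have three
  different pairings, delete these two letters and start from the
  cyclic order that follows them.  The same applies at the right end.
\end{enumerate}
Letters inserted by repeated use of (M5) form a \textbf{tail}.  Their
pairings are prescribed, but each letter may be either pair of its
pairing.  A \textbf{symmetry} is a permutation of the labels, possibly
combined with reading the word backwards and negating $\eps$.

\begin{thm} \label{thm:invariance}
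  Every Legendrian representative of a nontrivial two-bridge link is
  described by a word.  Two such oriented words describe Legendrian
  isotopic oriented links if and only if they are related by the moves
  {\rm(M1)--(M5)} and a symmetry.
\end{thm}

\subsection{Slopes}
\label{sec:slopes}

Arcs between marked points of a four-pointed sphere have slopes, which
are primitive vectors of $\zz^2$ up to sign.  The class of a slope
modulo $2$ records its pairing.  Opposite arcs of $\Gamma$ have equal
slopes, and the two slopes of a level span an edge of the Farey
tessellation.  By Lemma~\ref{lem:elementary}(1), the orientation of
$\zz^2$ can be chosen so that a letter of slope $v$ acts by
\begin{equation} \label{eqn:slope}
  \{v,w\}\longmapsto\{v,\ w+\det(v,w)\,v\}.
\end{equation}
Thus a letter moves from one side of a Farey triangle to the next, and
the two slopes of an edge lead into the two adjacent triangles.  Three
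consecutive letters with different pairings go once around a triangle.
It follows that the moves preserve the slopes of the two caps.

A word is \textbf{reduced} if it is nonempty, every block has at least
two letters, and neither cap has the pairing of the block next to it.
Let the block lengths be $n_1,\dots,n_m$.  By \eqref{eqn:slope}, the
slopes $e_0$ of the left cap, $e_1,\dots,e_m$ of the blocks, and
$e_{m+1}$ of the right cap can be signed so that
\begin{equation} \label{eqn:recursion}
  \det(e_i,e_{i+1})=1,\qquad e_{i+1}=n_ie_i-e_{i-1}.
\end{equation}
The link is therefore the two-bridge link with fraction
$[n_1,\dots,n_m]$; this fixes the convention for mirror images.
Expansions with all entries at least $2$ are unique, so the slopes of
the caps determine all of the $n_i$ and $e_i$.

\subsection{A Simple Example}
\label{sec:simple-ex}

Suppose that a reduced word begins with the letter $x$.  Two uses of
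(M5) insert the tail $\bar x\,y\,y\,x$.  Then (M3), (M1), and (M5)
give
\begin{equation} \label{eqn:end}
  x\cdots\ \sim\ \bar x\,y\,y\,x\,x\cdots\ \sim\
  x\,y\,y\,\bar x\,x\cdots\ \sim\ x\,y\,y\,x\,\bar x\cdots\ \sim\
  \bar x\cdots .
\end{equation}
By (M1), any letter of the first block may be complemented in this
way, without changing anything to the right of that block.  The
initial cyclic order is reversed each time.  The same holds for the
last block.  In particular, all reduced words with one block and given
pairings are related by moves.

\section{Applications}
\label{sec:apps}

Fix an oriented nontrivial two-bridge link $K$, together with a
labeling of the strands, their signs, and the cap slopes
$e_0,e_{m+1}$.  Call a word \textbf{standard} if it has these data.
The proof of Proposition~\ref{prop:plat} gives a standard word for
every Legendrian representative of $K$.

Let $G$ be the group of symmetries that preserve standard words.  A
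relabeling in $G$ fixes every pairing and preserves $\eps$.  The only
nontrivial one is the map $g$ that exchanges strands of equal sign.
Reading backwards can contribute to $G$ only if $(n_i)$ is a
palindrome.  Thus $G$ has order $2$ or $4$, and two standard words
describe isotopic links exactly when they are related by moves and an
element of $G$.

\subsection{Destabilization}
\label{sec:destab}

The first lemma is purely combinatorial.

\begin{lem} \label{lem:reduce}
  \begin{enumerate}
  \item A word with only a left cap is related by moves to a word
    $W_0$ followed by loops, where the first letter of $W_0$ (if any)
    does not have the pairing of the cap, and every block of $W_0$ but
    the last has at least two letters.
  \item A standard word is related by moves to a reduced word with
    loops inserted.
  \end{enumerate}
\end{lem}

\begin{proof}
  By (M4), loops may be set aside as they appear.  It suffices to show
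  that the remaining word can be shortened in each of three cases.

  First, suppose that the first letter has the pairing of the cap, and
  that in it $p$ passes up across $q$.  Use (M5) to insert the trip in
  which $p$ passes up across the other two strands.  The first three
  letters now form a loop.

  Second, suppose that the first case does not apply, and that the
  first block has one letter and is followed by another.  Then (M5)
  deletes two letters.

  Third, suppose that an inner block has one letter.  With its two
  neighbors it forms either a loop or a triangle
  $\Delta=(pq)(pr)(qr)$.  Let $s$ be the strand missed by $\Delta$,
  and let $x$ be the letter before $\Delta$.  If $s\notin x$, then
  (M2) gives $x\Delta=\Delta x$, so $\Delta$ moves to the left.  If
  $x=(su)$, then $u$ is an outer strand of $\Delta$.  By (M2),
  $\Delta$ can begin with a trip of $u$, and $x$ followed by this trip
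  is a loop.  If $\Delta$ reaches the cap, then by (M2) it can begin
  with a letter that has the pairing of the cap, and the first case
  applies.

  This proves (1).  For (2), make the same reductions at both ends.
  The process stops at a reduced word or at a word with at most one
  letter.  In the latter case $|\det(e_0,e_{m+1})|\le1$, so the link
  is trivial.
\end{proof}

\begin{thm} \label{thm:destab}
  Every Legendrian representative of $K$ is obtained by stabilizing
  the plat of a reduced standard word.  These plats all have
  $tb=\overline{tb}$.
\end{thm}

\begin{proof}
  The first statement is Lemma~\ref{lem:reduce}.  Let $w$ be the
  number of neutral letters minus the number of other letters.  It is
  preserved by moves and symmetries; for (M5), note that a cap is
  never parallel.  A loop lowers both $w$ and $tb$ by one.  By (Q2)
  and Theorem~\ref{thm:invariance}, $w-tb$ is constant on the
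  representatives of $K$.  Reduced standard words all have the same
  $w$, hence the same $tb$, which must be the maximum.
\end{proof}

\subsection{Maximal Representatives}
\label{sec:max}

Let $m\ge2$.  For a reduced standard word, let $k_i$ be the number of
letters of the $i$th block that involve strand $1$.  Let $\beta$ be
the cyclic order between the first two blocks.  It has two possible
values, reverse to each other, which will be written $\pm$.  Up to
(M1), the word is determined by $\beta,k_1,\dots,k_m$, and all values
occur.  By \eqref{eqn:end}, $k_1$ and $k_m$ can be changed at will.
What remains is an element
\[
  (\beta;k_2,\dots,k_{m-1})\in
  \mathcal D=\{\pm\}\times\prod_{i=2}^{m-1}\{0,\dots,n_i\}.
\]

\begin{defn}
  Let $2\le i\le m-1$, and suppose that $n_i=2$ and $k_i\ne1$.  An
  \textbf{exchange} at $i$ replaces $(k_{i-1},k_{i+1})$ by
  $(k_{i-1}\pm1,k_{i+1}\mp1)$, provided that the new values are in
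  range.  The entries $k_1$ and $k_m$ impose no restriction.  If
  $i=2$, the exchange also reverses $\beta$.
\end{defn}

\begin{thm} \label{thm:max}
  If $m=1$, then $K$ has a unique Legendrian representative with
  $tb=\overline{tb}$.  If $m\ge2$, these representatives are in
  bijection with the elements of $\mathcal D$ modulo exchanges and the
  action of $G$.
\end{thm}

The element $g$ fixes $k_i$ when the $i$th block is parallel, and
replaces it by $n_i-k_i$ otherwise.  It reverses $\beta$ exactly when
one of the first two blocks is parallel.

\begin{proof}
  The case $m=1$ follows from Theorem~\ref{thm:destab} and
  Section~\ref{sec:simple-ex}, so let $m\ge2$.  An exchange is the
  move (M3) with $yy$ the $i$th block, preceded by (M1) and
  \eqref{eqn:end} as needed.  It remains to show that moves cause no
  further identifications.

  A word related by moves to a reduced word has $tb=\overline{tb}$,
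  so the procedure of Lemma~\ref{lem:reduce} cannot produce a loop
  from it.  It is therefore a reduced word with tails attached, and it
  has no inner block of length one.  Assign to it the element of
  $\mathcal D$ given by that reduced word.

  The moves (M2) and (M4) never apply to such a word, and (M1) and
  (M5) do not change the assigned element.  In (M3), the letters $yy$
  form a whole block with a neighbor on each side.  A tail adds a
  letter to the end block next to it, so $yy$ is neither the first nor
  the last block of the reduced word.  If $yy$ lies in a tail, the
  move preserves $\beta$ and the inner blocks.  Otherwise it is an
  exchange.
\end{proof}

\begin{ex}
  For $[3,2,2]$, the first and last blocks are parallel.  There are
  four classes modulo exchanges: $k_2=0$, $k_2=2$, and $(\pm;1)$.  The
  element $g$ identifies them in pairs, leaving Chekanov's two $5_2$
  knots.

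  For $[3,2,2,2,2]$, exchanges preserve $k_2+k_4$.  The values
  $0,1,2,3,4$ of this sum carry $1,2,3,2,1$ classes, and $g$ reduces
  these nine classes to five.  This agrees with the count for the
  twist knot $7_2$ in \cite{env}.

  If $m\ge2$ and no inner entry equals $2$, there are no exchanges,
  and the representatives are the $G$-orbits on a set with
  $2\prod_{i=2}^{m-1}(n_i+1)$ elements.
\end{ex}

\subsection{Transverse Knots}
\label{sec:transverse}

For the rest of Section~\ref{sec:apps}, $K$ is a knot.  A loop can
then be carried to any strand, and only its sign matters.  Write
$\approx$ for the equivalence generated by moves and by inserting or
deleting negative loops.  By (Q3), the transverse representatives of
$K$ are the standard words modulo $\approx$ and $G$.

\subsubsection{Walks}

A \textbf{state} is a Farey edge together with a compatible cyclic
order.  It is \textbf{parallel} if one of its slopes is parallel; the
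signs then read $++--$.  Otherwise it is \textbf{alternating}, and the
signs read $+-+-$.  At an alternating state, the two letters of one
pairing are positive and the two letters of the other are negative.
Successive letters on one non-parallel pair have opposite signs.

Each Farey triangle has exactly one parallel vertex.  Join two
parallel slopes when they are opposite to the same Farey edge.  The
resulting graph $\tree$ is a tree, since each Farey edge separates the
disk.  The \textbf{vertex} of a parallel state is its parallel slope.
The vertex of an alternating state is the parallel slope reached by a
negative letter.

Neutral and negative letters preserve the vertex.  A positive letter
crosses the edge of $\tree$ that belongs to its triangle.  Its slope
is the end of the corresponding Farey edge about which letters lead
into the triangle of the new vertex, so the direction of crossing
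determines its pairing.  Thus a word traces a \textbf{walk} in
$\tree$, with one step for each positive letter.  Label each step by
the pair of that letter.

Number the Farey neighbors $u_j$ of a parallel slope $v$ so that a
neutral letter takes $\{v,u_j\}$ to $\{v,u_{j+1}\}$.  Give the edge
$\{v,u_j\}$ position $j$, and give $\{u_j,u_{j+1}\}$ position
$j+\frac12$.  Within the triangles at $v$, a neutral letter raises the
position by $1$ and any other letter lowers it by $\frac12$.  The
\textbf{turn} of a walk at $v$ is the position of the outgoing edge
minus that of the incoming edge.  A turn of $0$ is a backtrack.

Call the boundary between two consecutive non-parallel blocks an
\textbf{alternating boundary}.  The letters on its two sides have the
same sign, which will be called the sign of the boundary.

\begin{lem} \label{lem:line}
  Take a reduced standard word whose alternating boundaries are all
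  negative, and attach infinite tails.  A non-parallel block of length
  $n$ with $a$ alternating boundaries contains $(n-a)/2$ positive
  letters.  The turn between consecutive positive letters is $-1$ if
  they lie in one block, $n-1$ if they are separated by a parallel
  block of length $n$, and at most $-2$ otherwise.
\end{lem}

\begin{proof}
  Within a non-parallel block, let $j\in\{0,1,2\}$ be the number of
  its pairs whose next letter would be positive.  A positive letter
  lowers $j$ by one and a negative letter raises it by one.  The
  parallel states are those with $j=1$.  A block starts with $j=0$ at
  a negative alternating boundary, and ends with $j=2$ at one.  This
  gives the number of positive letters.

  By the rule for positions, the stretch from a positive letter to a
  later state of the block, with no positive letter in between,
  contributes $-j/2$ to the turn.  The stretch from a state to the
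  next positive letter contributes $-(2-j)/2$.  A non-parallel block
  without positive letters has two alternating boundaries and
  contributes $-1$.  Adding these contributions gives the turns.
\end{proof}

The walk in Lemma~\ref{lem:line} never backtracks, so it is a geodesic
line $\gamma$ in $\tree$.  Cut $\gamma$ at the turns other than
$\pm1$, and call the pieces \textbf{runs}.  The blocks of a tail have
length two and are alternately parallel and non-parallel, so the tails
lie in infinite runs.  Let $\ell_1,\dots,\ell_h$ be the lengths of the
finite runs.

These lengths can be read from the continued fraction.  Link two
non-parallel blocks if a parallel block of length two separates them.
Discard the resulting chains that contain the first or last block.
The $\ell_j$ are the nonzero sums of $(n_i-a_i)/2$ over the other
chains, where $a_i$ counts the alternating boundaries of the $i$th
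block.

\subsubsection{Labeled Walks Determine Words}

Starting from a parallel state, let $\sigma$ and $\sigma'$ be the
neutral letters on the positive and negative strands.  Let $\mu$ be
the trip in which the lower positive strand passes down across both
negative strands.  Let $\mu'$ be the trip in which the upper negative
strand passes up across both positive strands.  Then
\begin{equation} \label{eqn:free}
  \sigma\mu,\ \mu\sigma,\ \sigma'\mu',\ \mu'\sigma'
  \ \text{ are negative loops},\qquad
  \sigma\sigma'=\sigma'\sigma,\qquad \mu^2=\mu'^2,
\end{equation}
the two equalities being instances of (M1).

\begin{lem} \label{lem:walk}
  Two words without caps that have the same end states and the same
  labeled walk are equivalent under $\approx$.  Every labeled walk
  between the vertices of two given states is realized by a word
  between those states.
\end{lem}

\begin{proof}
  Every neutral or negative letter both begins and ends a negative
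  loop, so it is invertible modulo $\approx$.  A word between parallel
  states with no positive letter is a product of
  $\sigma,\sigma',\mu,\mu'$.  By \eqref{eqn:free}, it is equivalent to
  $\sigma^a\sigma'^b$ with $a\in\zz$ and $b\in\{0,1\}$.  The change of
  position determines $a+b$, and the final cyclic order then
  determines $b$.  Hence any two states with the same vertex are
  joined by a word without positive letters, and that word is unique
  modulo $\approx$.

  A positive letter $x$ that makes a given step can start from exactly
  two states, one parallel and one alternating.  These are joined by
  the negative letter $\bar x$, which commutes with $x$.  Both
  assertions follow.
\end{proof}

\subsubsection{The Classification}

Give a standard word infinite tails.  Far from the word, its walk
agrees with $\gamma$.  Call the word \textbf{efficient} if the whole
walk is $\gamma$.  In that case, let $c_j$ be the number of steps of
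the $j$th finite run whose label contains strand $1$.

\begin{thm} \label{thm:transverse}
  A transverse representative of the knot $K$ whose self-linking
  number is not maximal is determined by that number.  The
  representatives of maximal self-linking number are in bijection with
  the $G$-orbits of
  \[
    (c_1,\dots,c_h)\in\prod_{j=1}^h\{0,\dots,\ell_j\}.
  \]
  If $(n_i)$ is not a palindrome, there are
  $\bigl\lceil\frac12\prod_j(\ell_j+1)\bigr\rceil$ of them.
\end{thm}

\begin{proof}
  Each non-parallel block of a tail has one positive letter, which can
  be placed on either pair.  Any two standard words can be given
  finite tails that begin and end with neutral letters and have the
  same end states, with the labels in the tails chosen freely.

  \emph{Backtracks.}  The two labels of a backtrack have different
  pairings, so they share a strand.  Start at the parallel state from
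  which the first letter makes its step.  The positive loop of the
  shared strand then has exactly this labeled walk.  By
  Lemma~\ref{lem:walk}, deleting a backtrack deletes a positive loop.
  So every standard word is equivalent to an efficient word with
  positive loops inserted.

  One positive loop allows any label to be changed: insert a backtrack
  whose first step is the given step with the complementary label,
  immediately before that step, and cancel the last two of the three
  steps.  Thus all efficient words become equivalent after one
  positive stabilization.  This proves the first assertion, and shows
  that a word is efficient exactly when its self-linking number is
  maximal.

  \emph{Equal counts give equivalent words.}  From an alternating
  state at which $x$ is positive, the word $x\bar x$ makes two steps
  with turn $-1$.  For $y$ neutral, the word $xyy\bar x$ makes two
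  steps with turn $+1$.  By (M1), (M3), and Lemma~\ref{lem:walk}, the
  labels within a run can be permuted arbitrarily.  Given two
  efficient words with the same $c_j$, choose finite tails so that the
  counts also agree in the remaining parts of the infinite runs.  The
  words are then equivalent.

  \emph{The counts are invariant.}  All words equivalent to an
  efficient word are efficient.  Negative loops contain no positive
  letters, and (M5) affects only the infinite runs.  Each of
  (M1)--(M4) preserves the collection of positive letters that it
  involves, so it suffices to check that these lie in one run.

  Two positive letters in one Farey triangle cross the same edge of
  $\tree$, which is impossible here.  So (M2) and (M4) involve at most
  one positive letter.  Two positive letters in (M1) have turn $-1$.
  In (M3), if $y$ is neutral, then two positive letters have turn
  $+1$.  If $x$ is neutral, there is only one positive letter.  If
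  neither is neutral, then the boundaries in $x\,|\,yy\,|\,\bar x$
  have opposite signs, and the positive one gives a backtrack.

  Finally, $g$ replaces each $c_j$ by $\ell_j-c_j$, which gives the
  count.
\end{proof}

\begin{ex}
  For the twist knot $[3,2,\dots,2]$ with $2k-2$ entries equal to $2$,
  where $k\ge2$, there is one finite run, of length $k-1$.  This
  recovers the $\lceil k/2\rceil$ transverse knots of \cite{env}.
\end{ex}

\subsection{Stabilized Knots}
\label{sec:stabilized}

\begin{thm} \label{thm:stabilized}
  Let $\Lambda$ and $\Lambda'$ represent the knot $K$, with equal
  rotation numbers and with $tb(\Lambda)=tb(\Lambda')\le\overline{tb}-2$.
  If neither transverse push-off of $\Lambda$ has maximal self-linking
  number, then $\Lambda$ and $\Lambda'$ are Legendrian isotopic.  If
  one of them does, then $\Lambda$ and $\Lambda'$ are Legendrian
  isotopic exactly when their push-offs of that sign are transversely
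  isotopic.
\end{thm}

\begin{proof}
  In the cyclic order $p,q,r,s$, the two sides of
  \begin{equation} \label{eqn:flip}
    (pq)(pr)\,D(s)=U(p)\,(rs)(qs)
  \end{equation}
  are the same five letters.  So, given a suitable loop, any letter of
  a block and any letter of the next block can be complemented
  together.  This reverses the cyclic order between the two blocks and
  changes no other boundary.  Call it a \textbf{flip}.

  The signs of the loops can be read from \eqref{eqn:flip}.  At an
  alternating boundary of sign $\delta$, a flip reverses that sign and
  trades a loop of sign $-\delta$ for one of sign $\delta$.  At any
  other boundary, it requires a loop with the sign of the non-neutral
  letter, and returns a loop of the same sign.

  Write $\Lambda$ as a reduced standard word with $a_+$ positive and
  $a_-$ negative loops, where $a_++a_-\ge2$.  Call this description
  \textbf{mixed} if $a_+,a_-\ge1$.  If $a_+=0$ and some alternating
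  boundary is positive, a flip makes the description mixed.  If
  $a_+=0$ and all alternating boundaries are negative, the positive
  push-off is maximal by Lemma~\ref{lem:line}.  The same holds with
  signs reversed, as one sees by reversing the orientation of $K$.
  Two cases remain.

  \emph{Mixed descriptions.}  Any boundary can be flipped twice,
  restoring the loops.  With suitable choices of letters, this changes
  one $k_i$ by $2$ and nothing else.  A boundary that is not
  alternating can also be flipped once.  Together with
  \eqref{eqn:end}, this shows that $\Lambda$ depends only on $a_\pm$
  and the signs $\delta_j$ of the alternating boundaries.  Flipping a
  positive boundary and then a negative one shows that only $a_\pm$
  and $\sum\delta_j$ matter.

  Flips preserve $\rho=a_+-a_-+\sum\delta_j$.  Two mixed descriptions
  with the same $a_++a_-$ and the same $\rho$ are connected by flips
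  in one direction, and these pass through mixed descriptions only.
  Moreover, $r-\rho$ is constant, since after enough loops are added
  every description can be carried to a fixed reduced word.  Hence
  $tb$ and $r$ determine $\Lambda$.

  \emph{Maximal positive push-offs.}  Suppose that the positive
  push-offs are maximal and isotopic.  After applying an element of
  $G$, both knots are given by reduced words with negative alternating
  boundaries, with the same $c_j$, and with $a_+=0$ and $a_-\ge2$.
  Attach finite tails as in the proof of
  Theorem~\ref{thm:transverse}, so that the end states and the counts
  in all runs agree.

  In a non-parallel block, choose a pair $x$ that carries a positive
  letter, if there is one.  At an end of the block next to a parallel
  block, the outermost letter on $x$ can be made positive: if it is
  negative, flip it.  This uses one negative loop and does not change
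  the positive letters.  A block normalized in this way is determined,
  up to (M1), by $x$ and the number of positive letters on each pair.
  The cyclic orders at all boundaries are then determined as well, and
  so is the parity of the number of letters $\sigma$ in each parallel
  block.  By \eqref{eqn:free},
  \[
    \sigma'^2\,(\mu^2\sigma^2)=(\sigma'^2\mu'^2)\,\sigma^2 ,
  \]
  and each parenthesis is a pair of negative loops.  So $\sigma^2$ and
  $\sigma'^2$ are interchangeable in the presence of two negative
  loops.  It follows that $\Lambda$ depends only on the numbers of
  positive letters on the pairs of each block.

  Finally, suppose that two blocks are separated by a parallel block
  of length two, that the first has a positive letter on $x$, and that
  the second has a positive letter on $\bar x$.  Normalize so that
  these letters are next to the parallel block.  Both are positive, so  that block restores the cyclic order and has the form $yy$.  Then
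  (M3) exchanges $x$ and $\bar x$.  These exchanges connect all
  distributions with the same total in each run, so $\Lambda$ and
  $\Lambda'$ are isotopic.  The converse is clear.
\end{proof}

Theorems~\ref{thm:destab}, \ref{thm:max}, \ref{thm:transverse}, and
\ref{thm:stabilized} together give Theorem~\ref{thm:apps}.

\begin{rem}
  For $[2,2]$, the quantity $\rho$ shows that there are maximal
  representatives with different rotation numbers.  By \cite{eh},
  $[2,2]$ is the left-handed trefoil in the convention of
  Section~\ref{sec:slopes}, and $[3]$ is the right-handed one.
\end{rem}

\section{Proof of Invariance and Completeness}
\label{sec:invariance}

The proof of Theorem~\ref{thm:invariance} has three parts.  The first
identifies layers with words modulo (M1)--(M4).  The second shows that
(M5) accounts for the effect of shrinking a cap.  The third shows that
any two choices of caps can be shrunk until they agree.

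\subsection{Layers}
\label{sec:pf-layers}

From now on, $I$ and $J$ also denote the sets of marked points in
those arcs.  The word of $\langle I,J\rangle$ is the one in which each
strand of $I$ passes up across each strand of $J$ exactly once.  It is
unique up to (M1), and is empty for a trivial bypass.

\begin{prop} \label{prop:layers}
  Layers are in bijection with words without caps modulo
  {\rm(M1)--(M4)}.
\end{prop}

\begin{proof}
  By Theorem~\ref{thm:bypass}, every layer is a sequence of bypasses.
  Suppose that two sequences give the same layer.  They may refer to
  different product structures on $P\times[0,1]$, but these can be
  made to agree on $P\times\{0\}$ and near $\partial P\times[0,1]$,
  and are then isotopic \cite[Lemma~3.5]{waldhausen}.  So the
  sequences are related as in Theorem~\ref{thm:bypass}.  Every
  intermediate sequence describes the same tight layer, so all of its
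  levels have connected dividing set.  It remains to compare the
  exchange of disjoint bypasses with the moves.

  Let the attaching arcs have points $A,B,C$ and $A',B',C'$, and
  suppose that they can be used in either order.  Disjointness in
  $R_+$ means that $A',B'$ lie both inside or both outside $I$.
  Disjointness in $R_-$ means that $B',C'$ lie both inside or both
  outside $J$.  Exchanging $I$ and $J$ must preserve the cyclic order
  of $A',B',C'$, so these points do not lie in three different arcs.
  Up to interchanging the two bypasses, there are three possibilities.

  \begin{description}
  \item[(a)] The cyclic order is $A,A',B',B,C,C'$.  Call the five
    successive arcs $X_1,\dots,X_5$.  In either order, the bypasses
    produce $X_4X_1X_3X_5X_2$.
  \item[(b)] The cyclic order is $A,B,A',C,B',C'$.  With the same
    notation, either order produces $X_2X_5X_3X_1X_4$.
  \item[(c)] Each triple lies in a single arc of the other.
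  \end{description}

  In cases (a) and (b), no two strands cross twice, and $\Gamma$ can
  be cut at a point outside $I\cup J\cup I'\cup J'$.  The same is true
  in case (c) if one triple lies in the arc $L$ or $L'$ of the other
  bypass.  In all these situations the two orders give reduced
  expressions for the same permutation.  By the Matsumoto--Tits
  theorem, they are related by (M1) and (M2).

  In the rest of case (c), each triple lies in one of the two
  exchanged arcs of the other bypass.  Let $V$ and $V'$ be the
  disjoint intervals spanned by the two triples.  The first bypass
  takes the strands in an end segment of $V$ around the circle, across
  all strands outside $V$, to the other end of $V$.  The second does
  the same for $V'$.  If either end segment has no strands, that
  bypass is trivial and there is nothing to check.  If $V$ or $V'$
  contains just one strand, that bypass is a loop, and the relation
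  follows from (M4).

  Otherwise, let the cyclic order be $p,q,r,s$, with $p,q\in V$ and
  $r,s\in V'$.  Each bypass consists of one or two trips of a strand
  of its interval across the other interval, so it suffices to commute
  single trips.  For opposite directions, say $q$ up and $r$ down, the
  relation is
  \[
    (qr)(qs)(pr)(qr)=(qr)(pr)(qs)(qr),
  \]
  which is (M1).  For equal directions, say $q$ and $s$ up, it is
  \[
    (qr)(qs)(qs)(ps)=(ps)(qs)(qs)(qr),
  \]
  which is (M3).  Two downward trips give the other instances of (M3).
  Thus the word of a layer is well defined modulo the moves.

  Conversely, case (a) with $X_3$ and $X_5$ empty, and with $X_1$ and
  $X_3$ empty, gives
  \[
    \langle I_1I_2,J\rangle=\langle I_2,J\rangle\langle I_1,J\rangle,
    \qquad
    \langle I,J_1J_2\rangle=\langle I,J_1\rangle\langle I,J_2\rangle .
  \]
  So each bypass is the product of the letters of its word.  The move
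  (M1) exchanges disjoint letters.  The move (M2) exchanges a letter
  with a bypass that takes both of its strands across a third strand,
  and (M3) was just obtained.  In (M4), a letter that does not involve
  $p$ can be attached inside the long arc of the loop of $p$.  A
  letter that involves $p$ is a bypass in which one of the other three
  strands goes around across $p$, and it commutes with the loops of
  $p$ by case (c).  Hence every move preserves the layer.
\end{proof}

\begin{lem} \label{lem:backwards}
  A layer read from right to left has the reversed word.
\end{lem}

\begin{proof}
  Reversing the orientation of a level exchanges $R_+$ and $R_-$ and
  preserves the orientation of $\Gamma$, so cyclic orders are
  unchanged.  The moves (M1)--(M4) preserve length.  By
  Proposition~\ref{prop:layers}, single letters are therefore
  precisely the nontrivial layers that are not products of two
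  nontrivial layers.  It follows that the reverse of a letter is a
  letter, and the two cyclic orders determine which one.
\end{proof}

\subsection{Caps}
\label{sec:pf-caps}

\begin{lem} \label{lem:cap-move}
  The move {\rm(M5)} preserves the plat.
\end{lem}

\begin{proof}
  The two deleted letters form a trip of a strand $p$ across the two
  strands $r,s$ to which it is not joined by the cap.  They are the
  single bypass $\langle p,rs\rangle$ or $\langle rs,p\rangle$.  Its
  attaching arc lies near the segment of $\Gamma$ between $p$ and its
  partner.  It therefore lies on one of the two balls of the cap, away
  from the $1$-handle.

  The boundary of that ball has only two marked points, and on it one
  of the exchanged arcs is empty.  So the bypass is trivial there, and
  the ball together with the bypass is again a standard neighborhood
  of its Legendrian arc.  The cap together with the two letters is
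  thus a cap.  The right end is handled by Lemma~\ref{lem:backwards}.
\end{proof}

Proposition~\ref{prop:layers} and Lemmas~\ref{lem:backwards} and
\ref{lem:cap-move} show that words related by moves and symmetries
describe isotopic links.  The next lemma is the key to the converse.

\begin{lem} \label{lem:nested}
  Let $\mathcal C$ be a cap of a plat $\Lambda$.  Let
  $\mathcal C'\subset\mathcal C$ be a smaller cap, built from a
  Legendrian tunnel in $\mathcal C$ that is smoothly isotopic there to
  the original tunnel.  Then replacing $\mathcal C$ by $\mathcal C'$
  changes the word of $\Lambda$ by moves.
\end{lem}

\begin{proof}
  The region between the two caps is a layer; let $W$ be its word,
  with $\mathcal C'$ as its left cap.  By Lemma~\ref{lem:reduce}(1),
  $W$ is related by moves to a word $W_0$ followed by loops.  The two
  caps are the same rational tangle.  Hence the last Farey edge of
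  $W_0$ contains the slope $e_0$ of $\mathcal C'$.

  Suppose that $W_0$ has blocks of lengths $n_1,\dots,n_j$ with
  $j\ge1$.  Its last Farey edge is $\{e_j,e_{j+1}\}$, as in
  \eqref{eqn:recursion}.  Set $d_i=\det(e_0,e_i)$.  Since $n_i\ge2$
  for $i<j$, the sequence $0=d_0,d_1,\dots,d_j$ is strictly
  increasing, and $d_{j+1}=n_jd_j-d_{j-1}>0$.  Neither slope is $e_0$,
  a contradiction.  So $W_0$ is empty.

  It follows that $\mathcal C$ is isomorphic to a cap with the same
  boundary data followed by $k$ loops, that is, to a $k$-fold
  stabilization of itself.  Completing both to $\Lambda$ gives
  $tb(\Lambda)=tb(\Lambda)-k$, so $k=0$.  Thus $W$ is related by moves
  to the empty word.
\end{proof}

\subsection{Tunnels}
\label{sec:pf-tunnels}

Suppose that two words describe Legendrian isotopic links.  After an
ambient contact isotopy, they describe a single link $\Lambda$, using
two pairs of Legendrian tunnels $(\tau_0,\tau_1)$ and
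$(\tau_0',\tau_1')$.  By (Q4), the two pairs are smoothly isotopic
through tunnels for $\Lambda$, possibly after the order of the second
pair is reversed.  By Lemma~\ref{lem:backwards}, this reversal is a
symmetry.  Every isotopy of $\Lambda$ along itself extends to a
contact isotopy, so the feet of the tunnels may be assumed to stay
fixed.

During the smooth isotopy, the ends of $\tau_i$ may rotate about
$\Lambda$.  Perform the same rotations inside the cap of $\tau_i$, and
take a Legendrian approximation there.  This gives a Legendrian tunnel
$\tilde\tau_i$ that agrees with $\tau_i'$ near its feet.  The pair
$(\tilde\tau_0,\tilde\tau_1)$ is smoothly isotopic to
$(\tau_0',\tau_1')$ in the complement of $\Lambda$, relative to the
ends.  By Lemma~\ref{lem:nested}, passing from $\tau_i$ to
$\tilde\tau_i$ changes the first word only by moves.

By (Q2), the two pairs become Legendrian isotopic in the complement of
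$\Lambda$ after the tunnels are stabilized.  A stabilized tunnel lies
in the cap of the tunnel from which it came, so Lemma~\ref{lem:nested}
again shows that both words change only by moves.  An ambient contact
isotopy that fixes $\Lambda$ now carries one pair of caps to the
other, and hence one layer to the other.  By
Proposition~\ref{prop:layers}, the two words are related by (M1)--(M4)
after the strands are relabeled.

Together with Proposition~\ref{prop:plat}, this proves
Theorem~\ref{thm:invariance}, and with it Theorem~\ref{thm:overall}.
\qed

\end{document}
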